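\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\kk}{\Bbbk}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Der}{Der}

\begin{document}

\title{Hyperbolicity of hypersurfaces of degree $2n-2$ in $\PP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge4$ and every $d\ge 2n-2$, almost every hypersurface of degree $d$ in $\PP^n_{\C}$ is shown to be Kobayashi hyperbolic. The bound is sharp in each dimension. In particular, almost every sextic threefold is hyperbolic.

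\medskip
\noindent\textit{MSC}: 32Q45, 14J70, 32H30.\\
\textit{Keywords}: Kobayashi hyperbolicity; entire curves; jet differentials; foliations.
\end{abstract}

\section{Introduction}

Kobayashi \cite{Ko} conjectured that a generic hypersurface $X\subset\PP^n$ of large degree $d$ is hyperbolic. By Brody's theorem \cite{Br}, this means that every holomorphic map $\C\to X$ is constant. Hypersurfaces of degree at most $2n-3$ contain lines. For $n\ge4$ the expected threshold is $2n-2$: from this degree on, a very general hypersurface has no rational curve, by Voisin's refinement \cite{Vo} of the work of Clemens \cite{Cl} and Ein \cite{Ein}. Algebraic hyperbolicity in degree $2n-2$ is due to Yeong \cite{Ye} for $n\ge5$ and to Lou and Zhao \cite{LZ} for $n=4$.

Transcendental curves were excluded in large degree by Siu \cite{Siu} and Brotbek \cite{Bro}, and in polynomial degree by B\'erczi and Kirwan \cite{BK}. Recently Guo, Hou and Xie \cite{GHX1} proved that almost every hypersurface of degree $d\ge2n-2$ is hyperbolic when $n$ is very large. A companion paper, described in \cite[\S1.7]{GHX1}, brings this down to $n\ge13$ and leaves cases open for $n\le12$. The same authors then settled the case of surfaces, where the threshold is $5$ \cite{GHX2}. We treat all the remaining dimensions $4\le n\le12$, with a proof that is uniform in $n$.

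\begin{theorem}\label{main}
Let $n\ge4$ and $d\ge2n-2$. For $F\in H^0(\PP^n,\OO(d))$ outside a set of Lebesgue measure zero, the hypersurface $\{F=0\}$ is Kobayashi hyperbolic.
\end{theorem}

Hyperbolicity is an open condition in the Euclidean topology, so we obtain:

\begin{corollary}
For $n\ge4$, the space $\PP^n$ contains a hyperbolic hypersurface of degree $d$ if and only if $d\ge2n-2$. In that case the hyperbolic hypersurfaces form a dense open set of full measure.
\end{corollary}

We do not prove that this set contains a Zariski open set.

\medskip

The proof runs as follows. As in \cite{GHX1}, we want to deform an entire curve $f$ to first order when $F$ varies, and then use the positivity arguments of Clemens and Voisin. In \cite{GHX1} the curve is approximated in a parameter space whose degree is exponential in the characteristic of $f$. Some directions in the space of equations must then be discarded, which is possible only when that space is large. We replace it by a parameter space of fixed dimension and polynomial degree, and discard nothing.

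The first step uses Morse inequalities on jet spaces to put $f$ in a leaf of an algebraic foliation whose conormal space contains the positive part of the conormal bundle of $f$ (Theorem~\ref{fol}). The second step approximates leaves by algebraic hypersurfaces. It shows that, for almost every $F$, the curve deforms transversally to the foliation with polynomial bounds (Theorem~\ref{sard}). In degree $2n-2$ these deformations converge to an entire one. This produces a slowly moving line through $f$, and a second deformation, in the flag variety, gives a contradiction.

\section{Preliminaries}

Fix $n\ge4$ and $d\ge2n-2$, and put $V=H^0(\PP^n,\OO(d))$ and $\kappa=d-n-1$. Let $H$ be the hyperplane class. Discarding a null set of $F\in V$, we assume that $X=\{F=0\}$ is smooth and contains no rational curve \cite{Vo}. We have $K_X=\kappa H$.

Suppose that $X$ is not hyperbolic. By \cite{Br} there is a nonconstant $f:\C\to X$ with $\|f'\|\le1$. Its area is infinite, since it is not rational. Its characteristic function $T(r)$ therefore satisfies $T(r)=O(r^2)$ and $\log r=o(T(r))$.

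\subsection{Jet differentials}

For a smooth projective variety $W$, let $J_kW\to W$ be the bundle of $k$-jets of parametrized curves. Let $E^{GG}_{k,m}$ be the bundle of polynomials of weighted degree $m$ on its fibres, where derivatives of order $j$ have weight $j$. Put $h_k=1+\frac12+\dots+\frac1k$. We use the following consequence of the holomorphic Morse inequalities.

\medskip\noindent\textbf{Theorem \cite[Theorem 2.37]{De}.}
\textit{Let $w=\dim W$, let $\Gamma$ be a $\Q$-divisor with $K_W-\Gamma$ ample, and put $\delta_k=h_k/(kw)$. There is $c>0$ such that, for $k$ large and then $m$ large and divisible,}
\begin{equation}\label{morse}
h^0\bigl(W,E^{GG}_{k,m}\otimes\OO(-m\delta_k\Gamma)\bigr)\ \ge\ c\,\frac{h_k^{\,w}}{(k!)^w}\,\frac{m^{w+kw-1}}{(w+kw-1)!}.
\end{equation}

\subsection{Characteristic functions}

Let $\kk\subset\C$ be the algebraic closure of the field generated by the coefficients of $F$. Let $\mathcal M$ be the field of meromorphic functions of finite order on $\C$, with derivation $\partial=d/dz$. A \emph{model} is a smooth projective $\kk$-variety $W$ whose function field is a subfield of $\mathcal M$. It comes with a holomorphic map $f_W:\C\to W(\C)$ whose image lies in no proper $\kk$-subvariety.

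Each line bundle $\mathcal L$ on a model has a characteristic function $T_{\mathcal L}(r)$. It is additive in $\mathcal L$ and unchanged by pull-back to a higher model. We write $A\lesssim B$ if $A(r)\le B(r)+O(\log r)$ outside a set of radii of finite measure.

By Jensen's formula, $T_{\mathcal L}\gtrsim0$ if $f_W^*\mathcal L$ has a nonzero holomorphic section whose logarithmic norm has circle means at most $O(\log r)$. This applies to effective divisors. By the lemma on the logarithmic derivative, it also applies to sections bounded by a polynomial in the jets of $f_W$. In particular the tangent line $\tau_W\subset f_W^*T_W$ satisfies the tautological inequality $T_{\tau_W}\gtrsim0$ (cf.\ \cite{McQ}).

\subsection{Slopes}

Let $x=(x_1,\dots,x_n)$ be affine coordinates of $f$. Put
\[
K_j=\kk(z,x,\partial x,\dots,\partial^jx),\qquad K=\bigcup_jK_j.
\]
On models of subfields of $K$ we have $T_{\mathcal L}=O(T)$. Fix an ultrafilter on $(1,\infty)$ containing the sets whose complement has finite measure, and define
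\[
\deg\mathcal L=\lim T_{\mathcal L}(r)/T(r).
\]
This is nonnegative on effective divisors, so it is a movable curve class on each model \cite{BDPP}.

A \emph{bundle} will be a finite dimensional $K$-vector space, realized as a vector bundle on some such model, up to pull-back. Subspaces and quotients are again bundles: pass to a model on which the corresponding map to a Grassmann bundle is a morphism. A linear map is \emph{regular} if it is a morphism of vector bundles on some model. A regular bijection $E\to E'$ gives $\deg E\le\deg E'$.

Let $\mu_{\max}$ be the supremum of the slopes of nonzero subspaces, and $\mu_{\min}$ the infimum of the slopes of nonzero quotients. Both are finite. A lower bound on $\mu_{\min}$ passes to regular images, sums and extensions. If there is a subspace of slope greater than $c$, then such a subspace of least rank has $\mu_{\min}\ge c$. Finally
\begin{equation}\label{tensor}
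\mu_{\max}(E\otimes E')\le\mu_{\max}(E)+\mu_{\max}(E').
\end{equation}
Indeed, a given subspace of $E\otimes E'$ is a subbundle on some model, where this inequality is the tensor product theorem for movable classes \cite{GKP}.

\subsection{The flag variety}

Let $\Fl$ be the variety of pairs $(x,\ell)$, where $\ell\subset\PP^n$ is a line through $x$. Let $L$ be the Pl\"ucker class of $\ell$. Then $K_{\Fl}=-2H-nL$. The inverse image $X'$ of $X$ in $\Fl$ is smooth of dimension $2n-2$, and
\begin{equation}\label{flag}
K_{X'}=(d-2)H-nL.
\end{equation}

\section{Study of the kernel bundle}

Let $M=\ker(V\otimes\OO_X\to\OO_X(d))$, and let $M_1$ be the analogous bundle of linear forms. Let $\Gr_m(M)$ be the bundle of rank $m$ quotients of $M$, with universal quotient $Q$.

\begin{proposition}\label{nef}
\textup{(i)} For every $m$, the class $\det Q+m(1-\frac1d)H$ is nef on $\Gr_m(M)$.

\textup{(ii)} The class $\det Q+\frac{d-1}2H$ is nef on $\Gr_{d-1}(M)$.
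\end{proposition}

We begin with a lemma. Its filtration is the one used by Clemens and Ran \cite{CR}, and part (a) is a form of the scroll argument of Coskun and Riedl \cite{CoR}. Let $Z$ be a projective variety over $\kk$ or $\C$, with a morphism $x:Z\to X$. We modify $Z$ birationally whenever needed, and write $A\ge B$ if $A-B$ is $\Q$-effective.

\begin{lemma}\label{scroll}
Let $\ell$ be a family of lines through $x$, parametrized by $Z$. Let $I_\ell\subset x^*M$ be the bundle of forms vanishing on $\ell$.

\textup{(a)} We have $dL\ge H$.

\textup{(b)} A rank $j$ quotient of $I_\ell$ has determinant $\ge-jL$. A rank $j$ quotient of $x^*M/I_\ell$ has determinant $\ge-jH+\binom{j+1}2L$.

\textup{(c)} Every quotient $Q$ of $x^*M$ has a filtration of the following form. The first $s\ge0$ graded pieces have ranks $\gamma_i\ge2$ and determinants $\ge-H+L_i$, where $L_i$ is the Pl\"ucker class of a family of $\gamma_i$-planes through $x$. The last piece has rank $j\ge0$. If $j>0$, its determinant is $\ge-jH+\binom{j+1}2L$ for some family of lines through $x$.
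\end{lemma}

\begin{proof}
Let $E$ be the bundle of linear forms on $\ell$. It is globally generated of rank two, with determinant $L$, and
\[
x^*M/I_\ell=\OO(L-H)\otimes S^{d-1}E.
\]
Since $X$ contains no line, $F$ gives a nonzero section of this bundle. The bundle $E\simeq E^*(L)$ embeds in a sum of copies of $\OO(L)$, and (a) follows.

The bundle of linear forms vanishing on $\ell$ is globally generated after twisting by $L$. Hence so is $I_\ell$. The second assertion of (b) follows from the Wronskian isomorphism
\[
\textstyle\bigwedge^jS^{d-1}E\simeq S^j(S^{d-j}E)\otimes\OO\bigl(\binom j2L\bigr).
\]

For (c), note that $Q$ is spanned by the images of the maps $x^*M_1\to Q$ given by multiplication by forms of degree $d-1$. If one of these has generic rank $\gamma$, its kernel defines a family of $\gamma$-planes through $x$. The saturation of its image then has determinant at least $-H$ plus the Pl\"ucker class of that family. As long as some map has $\gamma\ge2$, divide by this saturation and continue.

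At the end we have a quotient of rank $j$ for which all the maps have rank at most one. If $j=1$, the same computation gives the claim. A linear space of maps of rank at most one has a common image or a common kernel. If $j\ge2$ it must have a common kernel. This kernel defines a family of lines $\ell$, the quotient kills $I_\ell$, and (b) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nef}]
Take for $Z$ a curve in $\Gr_m(M)$. Part (i) follows at once from (a) and (c).

For (ii), let $m=d-1$. If $H\cdot Z=0$ there is nothing to prove, so normalize degrees by $H=1$. Part (c) gives
\[
\deg Q\ge-\frac{m-j}2-j+\binom{j+1}2L.
\]
This is at least $-m/2$ if $j=0$ or if $L\ge\frac12$. Otherwise we have a family of lines with $\frac1d\le L\le\frac12$. Let $m-i$ be the rank of the image of $I_\ell$ in $Q$. By (b),
\[
\deg Q+\frac m2\ \ge\ \frac m2-(m-i)L-i+\binom{i+1}2L.
\]
The right side is affine in $L$. It equals $(m-i)(m-i-1)/(2d)$ at $L=\frac1d$, and $i(i-1)/4$ at $L=\frac12$. Both values are nonnegative.
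\end{proof}

\section{The foliation attached to an entire curve}

This section is devoted to the following theorem.

\begin{theorem}\label{fol}
Let $P_0\subset\Omega_X\otimes K$ be a subspace that annihilates $f'$ and has $\mu_{\min}(P_0)>0$. Then for some $l$ there is a $K_l$-subspace $\mathcal G\subset\Der_\kk(K_l)$, closed under brackets, such that $\partial\in\mathcal G\otimes K$ and $P_0$ annihilates the image of $\mathcal G$ in $T_X\otimes K$.
\end{theorem}

\subsection{Contact forms}

Put $\Omega=\Omega_{K/\kk}$. For a model $W$ we regard $\Omega_W$ as a subspace of $\Omega$. A subquotient $E$ of $\Omega_W$ inherits a bundle structure $E_W$. If $W'$ dominates $W$, the identity $E_W\to E_{W'}$ is regular. Thus $\deg E_W$ and $\mu_{\min}(E_W)$ can only increase with $W$.

If $W$ dominates the $z$-line $\PP^1$, then $\deg\tau_W=0$. This follows from the tautological inequality and the nonzero map $\tau_W\to T_{\PP^1}$, whose target has degree zero.

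For a form $\omega$ with $\omega(\partial)=0$, put $\nabla\omega=\iota_\partial d\omega$. Let $C_j$ be the space of such forms in $\Omega_{K_j/\kk}\otimes K$. It is defined over $K_{j+1}$, and $C_{j+1}=C_j+\nabla C_j$. So there are $l_0\ge1$ and $\nu\ge0$ such that, for $j\ge l_0$, the space $C_j/C_{j-1}$ has dimension $\nu$ and $\nabla$ maps it bijectively to $C_{j+1}/C_j$.

\begin{lemma}\label{der}
Let $E\subset\Omega_W$ be a subspace that is a subbundle on the model $W'$. Then $d$ induces a regular map $E_W\to\bigwedge^2(\Omega_{W'}/E)$. If $E$ annihilates $\partial$, then $\nabla$ induces a regular map $E_W\otimes\tau_{W'}\to\Omega_{W'}/E$, and
\[
\mu_{\min}\bigl((E+\nabla E)_{W'}\bigr)\ge\mu_{\min}(E_W).
\]
\end{lemma}

\begin{proof}
A local section of $E_W$ on $W'$ is a regular $1$-form, and its differential is linear modulo $E\wedge\Omega_{W'}$. The second map is obtained by contracting with $\tau_{W'}$. The inequality follows because $\deg\tau_{W'}\ge0$.
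\end{proof}

\subsection{An application of the Morse inequalities}

The next proposition is close to Demailly's theorem for singular directed varieties \cite{De}. We deduce it from the smooth case \eqref{morse}.

\begin{proposition}\label{graded}
For $j\ge l_0$ and every model $W$ with $C_j\subset\Omega_W$, we have $\deg(C_j/C_{j-1})_W\le0$.
\end{proposition}

\begin{proof}
We may suppose that $W$ is a model of $K_l$, with $l\ge j$, dominating the $z$-line. The spaces $C_i$ with $i<l$ are defined over $K_l$. So Lemma~\ref{der} reduces us to the case $j=l$, on another model of $K_l$. As $\deg\tau_W=0$, we must show that $\deg K_W\le\deg(C_{l-1})_W$.

Assume the contrary. Choose $A$ very ample and $\Gamma=K_W-\varepsilon A$, with $\varepsilon>0$ rational, so that
\begin{equation}\label{contra}
\deg\Gamma>\deg(C_{l-1})_W.
\end{equation}
Put $w=\dim W$ and $\rho=\nu+1$. Let $\mathcal D\subset T_W$ be the annihilator of $C_{l-1}$, which has rank $\rho$. On a modification $\widetilde W$, choose a complete flag of subbundles of the pull-back of $\Omega_W$ passing through $C_{l-1}$. Let $\mathcal L_1,\dots,\mathcal L_{w-\rho}$ be the graded pieces of $C_{l-1}$.

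Let $Z\subset\widetilde W\times_WJ_kW$ be the closure of the set of jets tangent to $\mathcal D$ at general points. Let $a_1,\dots,a_\nu$ be a transcendence basis of $K_l/K_{l-1}$. The general fibre of $Z$ is an affine space, with the first $k$ derivatives of $z,a_1,\dots,a_\nu$ as coordinates. The functions $\partial^ja_i$, $j\ge1$, are algebraically independent over $K_l$. Therefore no nonzero function on $Z$ defined over $\kk$ vanishes on all the jets
\begin{equation}\label{jets}
t\mapsto f_W(z+p(t)),\qquad z\in\C,\quad p\in t\,\Q[t].
\end{equation}

\emph{Leading coefficients.} The relative cotangent bundle of $J_kW\to W$ is filtered by the order of derivatives, with $k$ graded pieces $\Omega_W$. Our flag refines this to a complete flag. The conormal space of $Z$ induces $C_{l-1}$ in each of the $k$ pieces.

Let $s\ne0$ be a section as in \eqref{morse}, defined over $\kk$. Take its first nonzero fibrewise derivative along $Z$, and then the leading component of this symmetric tensor with respect to the flag. We obtain an exponent $e=(e_{ji})$, with $1\le j\le k$ and $1\le i\le w-\rho$, and a nonzero regular section on $Z$ of
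\[
\OO\Bigl(\sum e_{ji}\mathcal L_i-m\delta_k\Gamma\Bigr),
\]
homogeneous of weight $m'=m-\sum je_{ji}$. Evaluating it on the jets \eqref{jets} gives
\begin{equation}\label{bad}
\sum e_{ji}\deg\mathcal L_i\ \ge\ m\delta_k\deg\Gamma.
\end{equation}
Hence the left side of \eqref{morse} is at most the sum, over the exponents satisfying \eqref{bad}, of the dimensions of the spaces of possible leading coefficients.

\emph{Counting for one exponent.} Below, $C$ is independent of $k$, $m$ and $e$. Let $b_1,\dots,b_q$ be nonzero affine coordinates for the embedding given by $A$. The functions $(\log b_i)^{(j)}$ map $Z/\C^*$ birationally onto a subvariety $Z'\subset W\times P$, of dimension $N=w+k\rho-1$. Here $P$ is the weighted projective space with $q$ coordinates of each weight $1,\dots,k$. Let $\zeta$ be its hyperplane class.

The logarithmic derivatives bound the ordinary jets. Multiplying by fixed sections, we can thus regard a leading coefficient as a section of $m'\zeta+tA$ on a resolution of $Z'$, with $t\le C(|e|+m\delta_k)$.

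On $\mathcal D$ there are $q-\rho$ independent linear relations among the $(\log b_i)'$, with coefficients polynomial in $b$. Differentiating them does not raise the degree in $b$. So $Z'$ is a component, of the expected codimension, of an intersection of $q-\rho$ divisors of each class $j\zeta+CA$, $1\le j\le k$. These classes are nef and $\zeta^{kq-1}=(k!)^{-q}$, so
\[
(m'\zeta+tA)^N\cdot Z'\le(m'\zeta+tA)^N\prod_{j\le k}(j\zeta+CA)^{q-\rho}
\le C\,\frac{m'^N}{(k!)^\rho}\Bigl(\frac{Nt}{m'}+h_k\Bigr)^w.
\]
For fixed $k$, the dimension of the space of leading coefficients is at most this number divided by $N!$, plus $o(m^N)$ uniformly in $e$.

\emph{Summation.} Let $m\to\infty$. The sum over $e$ becomes an integral in the variables $je_{ji}/m$, with density proportional to $(m'/m)^N$. This is the law of $(Y_{ji}/\Sigma)$, where the $Y_{ji}$ are independent standard exponential variables, $\Sigma=Y_0+\sum Y_{ji}$, and $Y_0$ is an independent gamma variable of parameter $N+1$. Put
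\[
U_i=\sum_j\frac{e_{ji}}{m\delta_k}=\frac{kw}{\Sigma}\cdot\frac1{h_k}\sum_j\frac{Y_{ji}}j.
\]
Comparison with \eqref{morse} gives
\[
c\le C\;\mathbb E\Bigl[\mathbf 1_{\{\sum U_i\deg\mathcal L_i\ge\deg\Gamma\}}\Bigl(\bigl(1+\textstyle\sum U_i\bigr)\Sigma/Y_0\Bigr)^w\Bigr].
\]
As $k\to\infty$, each $U_i$ tends to $1$ in probability, because $\sum_jY_{ji}/j$ has mean $h_k$ and bounded variance. By \eqref{contra}, the probability of the event tends to zero. The other factor is bounded in $L^2$. So the right side tends to zero, a contradiction.
\end{proof}

\subsection{Absence of positive directions}

We now use the hypothesis that $X$ has no rational curve. The argument adapts the algebraicity criterion of Bost \cite{Bo}, Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP}.

\begin{lemma}\label{toroidal}
Let $E_0\subset E\subset K$ be finitely generated fields over $\kk$, with $E_0$ algebraically closed in $E$. Suppose that the general fibre of the corresponding fibration is not uniruled. Then for every $\eta>0$ there is a model $W$ of $E$ with $\deg\bigl(\Omega_W/(\Omega_{E_0/\kk}\otimes K)\bigr)\ge-\eta$.
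\end{lemma}

\begin{proof}
By \cite{AK}, the fibration is birational to a toroidal morphism $W\to W_0$ of smooth projective varieties. Let $B$ be the boundary of $W$ and $\mathcal F$ the relative tangent sheaf. A foliation whose canonical class is not pseudoeffective has uniruled leaves \cite{CP}. Thus $\deg K_{\mathcal F}\ge0$.

The image of $\bigwedge^{\operatorname{rk}\mathcal F}\Omega_W\to\OO(K_{\mathcal F})$ is $I\cdot\OO(K_{\mathcal F})$ for an ideal $I$. The degree to be estimated is $\deg K_{\mathcal F}-\deg I$, where $I$ is viewed as a divisor on its blow-up.

The morphism is locally monomial. So $I$ is locally generated by square-free monomials in the boundary coordinates $y_i$, without common factor. For every divisorial valuation $v$ it follows that
\[
v(I)\le\sum_iv(y_i)-\max_iv(y_i)=v(B)-v(B'),
\]
where $B'$ is the reduced boundary of the barycentric subdivision of $W$. Hence $\deg I\le\deg B-\deg B'$. Iterate the subdivision. The degrees of the boundaries decrease and are nonnegative, so their successive differences tend to zero.
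\end{proof}

\begin{proposition}\label{bm}
For every $\varepsilon>0$ there are a model $W$ and a subspace $E\subset\Omega_W$, containing $C_0$ and annihilating $\partial$, with $\mu_{\min}(E_W)\ge-\varepsilon$.
\end{proposition}

\begin{proof}
Let $P\subset\Omega$ be the union of the finite dimensional subspaces that have $\mu_{\min}\ge-\varepsilon$ on some model. It is a subspace containing $dz$. The projection $\omega\mapsto\omega-\omega(\partial)dz$ is regular after twisting by $\tau_W\otimes\Omega_{\PP^1}$, which has degree zero. It therefore suffices to show that all the $dx_i$ belong to $P$.

For every model $W$, the bundle $N_W=\Omega_W/(\Omega_W\cap P)$ satisfies
\begin{equation}\label{negative}
\mu_{\max}(N_W)\le-\varepsilon.
\end{equation}
Indeed, choose $E'\supset\Omega_W\cap P$ with $\mu_{\min}\ge-\varepsilon$ on a higher model. If \eqref{negative} failed, $N_W$ would have a nonzero subspace with $\mu_{\min}\ge-\varepsilon$. Its inverse image in $\Omega_W+E'$ would then lie in $P$, which is absurd. By \eqref{negative}, \eqref{tensor} and Lemma~\ref{der}, we have $dP\subset P\wedge\Omega$.

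Suppose that the $dx_i$ span modulo $P$ a space $N$ of dimension $s>0$, with basis $dx_1,\dots,dx_s$. Let $K^1$ be the field of those $a\in K$ for which $da$ lies in $N$ modulo $P$. Write $da\equiv\sum_{i\le s}\delta_i(a)\,dx_i$. Differentiating gives $\sum d\delta_i(a)\wedge dx_i=0$ in $\bigwedge^2(\Omega/P)$. By Cartan's lemma, the $\delta_i$ are commuting derivations of $K^1$. Let $K'$ be their field of constants.

Let $\mathcal H$ be the trivial bundle with basis the monomials $\sigma$ of degree at most $D$ in $x$. Put
\[
\mathcal H_q=\Bigl\{(c_\sigma):\ \sum c_\sigma\delta^\beta\sigma=0\text{ for }|\beta|<q\Bigr\}.
\]
Then $\mathcal H_q/\mathcal H_{q+1}$ embeds in $S^qN$. Choose a tower of models $W_0,W_1,\dots$ of subfields of $K^1$, with $W_0$ mapping to $X$, such that $N_{W_i}$ is a vector bundle on $W_{i+1}$. A local section of $N_{W_i}^*$ is a derivation $\OO_{W_i}\to\OO_{W_{i+1}}$. Composing $q$ such derivations shows that
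\[
\mathcal H_q/\mathcal H_{q+1}\to N_{W_0}\otimes\dots\otimes N_{W_{q-1}}\otimes\OO(D)
\]
is regular. So the source has slope at most $D-\varepsilon q$.

On the other hand $\mathcal H/\mathcal H_\infty$ has nonnegative degree. At least half of its rank therefore comes from the indices $q\le2D/\varepsilon$, and this rank is $O(D^s)$. By the Wronskian criterion, it is the dimension of the $K'$-span of the monomials. Thus $K'(x)$ has transcendence degree $s$ over $K'$.

Choose a finitely generated $E_0\subset K'$ with the same property, algebraically closed in $E_0(x)$. For each model $W$ of $E_0(x)$ we have $N_W=\Omega_W/(\Omega_{E_0/\kk}\otimes K)$. The general fibre is birational to a subvariety of $X$, so it is not uniruled. Now Lemma~\ref{toroidal} contradicts \eqref{negative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fol}]
Replace $P_0$ by its image in $C_0$, which has $\mu_{\min}\ge\mu$ for some $\mu>0$. We claim that the spaces $P_j=\sum_{i\le j}\nabla^iP_0$ stabilize. If not, $\dim P_j\ge j$ for all $j$.

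Choose $\varepsilon$ with $\varepsilon\nu<\mu$. Take $E\subset C_l$ as in Proposition~\ref{bm}, and put $E_j=\sum_{i\le j}\nabla^iE$. Then
\[
P_j\subset C_j\subset E_j\subset C_{j+l}.
\]
Fix $j\ge l_0$ and a sufficiently high model. By Lemma~\ref{der} we have $\mu_{\min}(P_j)\ge\mu$, $\mu_{\min}(E_j)\ge-\varepsilon$, and $\mu_{\min}(C_i)\ge-C$ for $i\le j+l$, with $C$ independent of $j$. The first two bounds give
\[
\deg(E_j/C_{l_0})\ge(\mu-\varepsilon\nu)j-O(1).
\]
By Proposition~\ref{graded}, $\deg(C_j/C_{l_0})\le0$. By the same proposition and the third bound, every subspace of $C_i/C_{i-1}$ with $j<i\le j+l$ has degree at most $C\nu$. Hence $\deg(E_j/C_{l_0})\le Cl\nu$. For large $j$ this is a contradiction, and the claim follows.

Choose $l$ so that $\bigcup P_j=\mathcal T\otimes K$ with $\mathcal T\subset\Omega_{K_l/\kk}$. Let $\mathcal G$ be the space of Cauchy characteristics of $\mathcal T$. These are the derivations $v$ such that $\omega(v)=0$ and $\iota_vd\omega\in\mathcal T$ for all $\omega\in\mathcal T$. This space is closed under brackets, and $\partial\in\mathcal G\otimes K$.
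\end{proof}

\section{Deformations of entire curves}

A \emph{foliated family} consists of the following data, defined over $\overline\Q$:
\begin{itemize}
\item a smooth affine variety $\W$, whose coordinates $y_i$ include the components of a map $\pi:\W\to V$ and functions $u_1,\dots,u_\rho$;
\item commuting regular vector fields $D_1,\dots,D_\rho$ with $D_iu_j=\delta_{ij}$ and $D_i\pi=0$.
\end{itemize}
There are countably many foliated families. The forms $\theta_i=dy_i-\sum_j(D_jy_i)\,du_j$ span the conormal bundle of the foliation. An \emph{integral curve over $F$} is a meromorphic map $g=(g_i/g_0)_i$ from $\C$ to $\pi^{-1}(F)$, with all the $g_i$ entire of finite order, such that $g'=\sum_j(u_j\circ g)'D_j$.

\begin{theorem}\label{sard}
For almost every $F\in V$ the following holds. Let $g$ be an integral curve over $F$ in a foliated family, let $e\in V$ be a monomial, and let $c>0$. Then there is $C$ such that, for all large $R$, there are vectors $v_R(z)\in T_{g(z)}\W$, defined for $|z|\le2R$ and $g_0(z)\ne0$, with these properties.

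\textup{(a)} We have $d\pi(v_R)=e$ and $|dy_i(v_R)|\le R^C|y_i|$.

\textup{(b)} Each function $g_0^a\,\theta_i(v_R)$ is within $\exp(-R^c)$ of a function holomorphic on $|z|\le2R$. The integer $a$ depends only on the family.

\textup{(c)} Every point where $g_0\ne0$ has a neighbourhood on which $(\theta_i(v_R))_i$ is within $o(1)$, as $R\to\infty$, of a solution of the variational equation of the foliation along $g$.
\end{theorem}

\subsection{A Sard lemma}

The next statement is in the spirit of Yomdin's quantitative Sard theorem \cite{Yo}. The \emph{complexity} of a semialgebraic set is a bound for the number and the degrees of the polynomials defining it. In a fixed number of variables, quantifier elimination and cylindrical decomposition increase the complexity at most polynomially \cite{BPR}. The same is therefore true of choosing a section and of taking a partial derivative.

\begin{lemma}\label{semi}
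Fix $\W$, $e$ and a cube in $V$. There is $C$ with the following property. Let $\Psi$ be a set of at most $N$ complex valued polynomials, of degree at most $N$, in the real coordinates of $\W\times\W$, where $N\ge2$. Then, for $F$ in the cube outside a set of measure $N^{-2}$, every $p\in\pi^{-1}(F)$ has a lift $h\in T_p\W$ of $e$ such that every $y\in\pi^{-1}(F)$ has a lift $v\in T_y\W$ of $e$ with
\[
|d\psi(h,v)|\le N^C|\psi(p,y)|\qquad\text{for all }\psi\in\Psi.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a real semialgebraic function of one variable, of complexity $N_1$. We first show that the set $\{|\varphi'|>\Lambda|\varphi|\}$ has length at most $N_1^{O(1)}/\Lambda$. Up to finitely many points, it is a union of $N_1^{O(1)}$ intervals on which $\varphi$ is analytic and nonzero and satisfies an equation $\sum a_i\varphi^i=0$ of degree at most $N_1$.

Such an interval, of length $l$, contains one of length $l'=l/N_1^{O(1)}$ that is at distance at least $l'$ from the roots of the nonzero $a_i$. There $|a_i'/a_i|\le N_1/l'$. If $\Lambda l'>4N_1$, each function $\log|a_i\varphi^i/a_j\varphi^j|$ with $i\ne j$ is monotone, with derivative at least $\Lambda/2$ in absolute value. At every point, the two largest terms of the equation have ratio at most $N_1$. Hence $l'\le N_1^{O(1)}/\Lambda$, as required.

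Now let $A$ be the set of $F$ for which the conclusion fails with $\Lambda$ in place of $N^C$. On $A$, choose semialgebraically a point $p(F)$ at which it fails. Then choose $y(F)$ at which it fails for $h=\partial_ep(F)$. These maps have complexity $N^{O(1)}$, independently of $\Lambda$, and are smooth near almost every point of $A$.

The vector $v=\partial_ey(F)$ is a lift of $e$. So at almost every point of $A$, the real or imaginary part $\varphi$ of one of the functions $\psi(p(F),y(F))$ satisfies $|\partial_e\varphi|>\Lambda|\varphi|$. By Fubini's theorem, $A$ has measure at most $N^{O(1)}/\Lambda$.
\end{proof}

\subsection{Auxiliary polynomials}

We use the standard minimum modulus estimate. If $q\not\equiv0$ is entire of finite order, then $q$ has $R^{O(1)}$ zeros in $|z|\le R$. At points of this disc whose distance from the zeros is at least $\delta\in(0,1)$, we have $\log|q|\ge-R^{O(1)}\log(R/\delta)$.

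\begin{proof}[Proof of Theorem~\ref{sard}]
For $y\in\W$ and small $s\in\C^\rho$, put $y[s]=\exp(\sum s_iD_i)y$. Let $v[s]$ be the image of $v\in T_y\W$ under this flow. For a large integer $t$, put
\[
\Delta=t^{5\rho+1},\qquad k=\Delta t^5,\qquad\lambda=\exp(-t^3).
\]

\emph{Step 1: the null set.} Let $w$ be one of the coordinates, and let $p\in\W$. By counting dimensions, there is a nonzero polynomial $\sigma(u,w)$ in $\rho+1$ variables, of degree at most $\Delta$, such that $\sigma(p[s])$ vanishes to order at least $k$ at $s=0$.

We can take $\sigma$ from a list of $t^{O(1)}$ polynomials whose coefficients are polynomials of degree $t^{O(1)}$ in the real coordinates of $p$. To see this, let $A(p)$ be the matrix of the linear conditions. Let $\sum c_i\xi^i$ be the characteristic polynomial of $A^*A$. If $\ker A$ has dimension $j$, then $\sum_{i\ge j}c_i(A^*A)^{i-j}$ is a nonzero multiple of the projection onto $\ker A$. The list consists of the columns of these matrices, for all $j$.

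Put $\sigma_j=\partial_w^j\sigma/j!$. Let $\Psi_t$ consist of the coordinates of $y$ and, for every $w$ and every $\sigma$ in the list, of the following functions of $(p,y)$: the coefficients of $\sigma$, and the Taylor coefficients of order at most $20\Delta$ of the functions $s\mapsto\sigma_j(y[s])$. Apply Lemma~\ref{semi} to $\Psi_t$, with $t\le N\le t^{O(1)}$. By the Borel--Cantelli lemma, almost every $F$ satisfies its conclusion for all large $t$. We require this for all families, all $e$ and a countable covering of $V$ by cubes.

Now let $g$ be an integral curve over such an $F$. After a translation, $g_0(0)\ne0$. Choose $c_0$ such that $\log|g_i|\le R^{c_0}$ on $|z|\le10R$ for large $R$. Take $t=\lceil R^{c_1}\rceil$, with $c_1$ sufficiently large in terms of $c$ and $g$. Put $p=g(0)$. The lemma gives one vector $h$ and, for each $z$, a vector $v(z)$ at $g(z)$. Property (a) holds.

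\emph{Step 2: the polynomial is small along the curve.} In this step and the next, $C$ depends only on the family. Fix $w$ and a polynomial $\sigma$ as above, scaled so that its largest coefficient has modulus $1$. Its derivative $\dot\sigma$ in the direction $h$ has coefficients at most $t^C$.

Let $|z_0|\le3R$ with $|g_0(z_0)|\ge e^{-t}$, and put $y=g(z_0)$ and $v=v(z_0)$. Their norms are at most $e^{Ct}$. On the polydisc $|s|\le e^{-t^2}$ the flow is defined, with $|y[s]-y|\le1$ and $|v[s]|\le2|v|$. On this polydisc the functions
\[
S_j(s)=\sigma_j(y[s]),\qquad E_j(s)=\dot\sigma_j(y[s])+d\sigma_j(v[s])
\]
are bounded by $e^{C\Delta t}$. On $|s|\le2\lambda$ they are therefore within $\lambda^{10\Delta}$ of their Taylor polynomials of degree $20\Delta$. Put $m_j=\max_{|s|\le\lambda}|S_j|$.

For $|\beta|\le20\Delta$, the function $(D^\beta\sigma)\circ g$ vanishes at $0$ to order at least $k-20\Delta$. After multiplication by $g_0^{C\Delta}$ it is entire, and bounded by $e^{C\Delta t}$ on $|z|\le6R$. The Schwarz lemma bounds its value at $z_0$ by $e^{-\Delta t^4}$. Hence $m_0\le\lambda^{9\Delta}$.

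By Cauchy's estimates, $|\sigma|$ reaches $\lambda^\Delta e^{-C\Delta t}$ on the polydisc of radii $(\lambda,1)$ about $(u(y),w(y))$. Expanding in $w$ about $w(y[s])$, we get $\max_jm_j\ge\lambda^{2\Delta}$. Choose $j$ maximizing $m_j\lambda^{4j}$. Then
\begin{equation}\label{gap}
j\ge1,\qquad m_j\ge\lambda^{6\Delta},\qquad m_{j-1}\le\lambda^4m_j.
\end{equation}
Let $s_*$, with $|s_*|\le\lambda$, be a point where $|S_j|=m_j$. By Bernstein's inequality, $|S_j|\ge m_j/2$ on the polydisc $\Pi$ of radius $\lambda/\Delta^2$ about $s_*$.

\emph{Step 3: nearby vectors agree.} Let $\theta$ be the form $\theta_i$ attached to $w$, and put $\vartheta(s)=\theta(v[s])$. We have
\[
E_{j-1}=\dot\sigma_{j-1}(y[s])+jS_j\vartheta+\sum_idu_i(v)\,\frac{\partial S_{j-1}}{\partial s_i}.
\]
By the choice of $\Psi_t$, each Taylor coefficient of $E_{j-1}$ of order at most $20\Delta$ is bounded by $t^C$ times the corresponding coefficient of $S_{j-1}$. Together with \eqref{gap} and Cauchy's estimates, this gives
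\begin{equation}\label{approx}
|\dot\sigma_{j-1}(y[s])+jS_j(s)\vartheta(s)|\le\lambda^{5/2}m_j\qquad\text{for }|s|\le\lambda\Bigl(1+\frac1{20\Delta}\Bigr).
\end{equation}

Let $|z_1-z_0|\le\lambda^{5/4}$. Then $g(z_1)=y[s_1]$ with $|s_1|\le\lambda^{6/5}$. By Bernstein's inequality, $|S_{j-1}|\le4\lambda^4m_j$ on $|s-s_1|\le\lambda$. The same argument at $z_1$, with the same $j$ and the same $\dot\sigma$, shows that \eqref{approx} also holds on $\Pi$ for $\vartheta_1(s)=\theta(v(z_1)[s-s_1])$. Thus
\[
|\vartheta-\vartheta_1|\le4\lambda^{5/2}\quad\text{on }\Pi.
\]
This difference is holomorphic and bounded by $e^{Ct}$ on $|s|\le\frac12e^{-t^2}$. Its gradient at $s_*$ is at most $C\Delta^2\lambda^{3/2}$. Taylor's formula at $s_*$, with second order remainder, gives
\begin{equation}\label{coherent}
\bigl|\theta(v(z_1))-\theta(v(z_0)[s_1])\bigr|\le\lambda^{7/4}.
\end{equation}

\emph{Step 4: conclusion.} As a function of $z_1$, the second term in \eqref{coherent} is a component of a holomorphic solution of the variational equation. Near a fixed point where $g_0\ne0$, this equation has a bounded fundamental matrix with bounded inverse. Adding the errors along a segment gives a total error $O(\lambda^{1/2})$. This proves (c).

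For (b), glue the local holomorphic functions by a partition of unity at scale $\lambda^{5/4}$. On $\{|z|\le3R,\ |g_0|\ge e^{-t}\}$ we get a smooth function $\tilde\theta$ with
\[
|\tilde\theta-\theta(v)|\le\lambda^{7/4},\qquad|\bar\partial\tilde\theta|\le C\lambda^{1/2}.
\]
By (a), we can choose $a$ so that $|g_0^{a-1}\theta(v)|\le\exp(R^{c_0+1})$. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\Theta=\chi(e^t|g_0|)\,g_0^a\,\tilde\theta$.

The function $\Theta$ is within $e^{-t/2}$ of $g_0^a\theta(v)$. We have $|\bar\partial\Theta|\le\lambda^{1/3}$ where $|g_0|\ge2e^{-t}$. On the complement, $|\bar\partial\Theta|\le\exp(R^{c_0+2})$, and this complement has area at most $e^{-\sqrt t}$ by the minimum modulus estimate. The Cauchy transform of a bounded function is at most a constant times its supremum times the square root of the area of its support. Subtracting the Cauchy transform of $\bar\partial\Theta$ proves (b).
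\end{proof}

From now on $F$ lies outside the null set of Theorem~\ref{sard}. Call a family of functions $h_R$ \emph{admissible} if it is a fixed polynomial, with coefficients in $\mathcal M$, in the functions $\theta_i(v_R)$ and $\theta_i(v_{2R})$ for the various $e$.

\begin{lemma}\label{hol}
Let $h_R$ be admissible, and let $c_0\ge1$. There is an entire function $q\not\equiv0$ of finite order such that the following holds if $c$ is chosen large enough. Suppose that $R$ is large and that $|h_R|\le\exp(R^{c_0})$ on $|z|\le2R$, away from the zeros of $q$. Then there is a holomorphic function on $|z|\le R$ that is within $\exp(-R^{c_0})$ of $h_R$ at all points whose distance from the zeros of $q$ is at least $e^{-R}$.
\end{lemma}

\begin{proof}
Choose $q$ to clear the denominators, including the powers of $g_0^a$. By (b), $qh_R$ is within $\exp(-R^c/2)$ of a holomorphic function $A$. Remove the discs of radius $\exp(-R^{c_0+1})$ about the zeros of $q$. For $c$ large, $A/q$ is within $\exp(-R^{c_0+1})$ of $h_R$ outside these discs.

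Apply Cauchy's formula to $A/q$, using a circle of radius between $3R/2$ and $2R$ that avoids the discs. The integral over this circle is the required function. The other integrals are negligible, since their contours have total length at most $R^{O(1)}\exp(-R^{c_0+1})$.
\end{proof}

We shall apply the lemma to sections of norm $R^{O(1)}$ of bundles $\mathcal L\otimes f^*\OO(j)$, where $j\in\mathbb Z$ and $\mathcal L$ is the pull-back of a globally generated line bundle by a map of finite order. Trivialize by reduced representations of finite order. Their logarithmic norms are at most $R^{O(1)}$. For $f$ the logarithmic norm is also at least $-R^{O(1)}$, by Harnack's inequality, because its Laplacian is bounded. So the hypothesis of the lemma holds.

We include a coordinate of each representation as a factor of $q$, and take $c_0$ large. The approximation then holds in norm, with error at most $e^{-R}$. We call a point \emph{good} if its distance from the zeros of $q$ is at least $e^{-|z|}$. All circles $|z|=r$ consist of good points, apart from a set of radii of finite measure.

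\subsection{An inequality of Clemens type}

Let $(\mathbf P,Y)$ be either $(\PP^n,X)$ or $(\Fl,X')$, and let $\hat f:\C\to Y$ be a lift of $f$. Let $E\subset\mathcal M$ be a finitely generated field over $\kk$ containing the coordinates of $\hat f$. Let $\mathcal G\subset\Der_\kk(E)$ be a subspace closed under brackets, with $\partial\in\mathcal G\otimes\mathcal M$. Let $S\subset\hat f^*T_Y$ be a subbundle of corank $m$, defined over $\mathcal M$, containing the image of $\mathcal G$.

\begin{proposition}\label{clemens}
If $\det Q+aH$ is nef on $\Gr_m(M)$, then for every $\varepsilon>0$
\[
-T_{\det(T_Y/S)}\lesssim(a+\varepsilon)T.
\]
\end{proposition}

\begin{proof}
Choose $u_i\in E$ whose differentials form a basis of $\mathcal G^*$. The elements $D_i$ of the dual basis commute. Take a smooth finitely generated $\overline\Q$-subalgebra of $E$, stable under the $D_i$. We include among its generators the $u_i$, the coefficients of $F$, and the affine coordinates of $\hat f$ (using Pl\"ucker coordinates for the line). This defines a foliated family and an integral curve over $F$.

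Project the vectors of Theorem~\ref{sard} to $T_{\mathbf P}/S$ and extend linearly. We get maps $\xi_R(z):V\to T_{\mathbf P}/S$, of norm $R^{O(1)}$, with admissible entries. Since the equation of the hypersurface holds identically on $\W$, they satisfy
\begin{equation}\label{variation}
G(f)+dF(\xi_R(G))=0\qquad(G\in V).
\end{equation}

For $A\in\operatorname{End}(\C^{n+1})$, let $G_A$ be the derivative of $F$ along the linear vector field $A$. The map $A\mapsto G_A$ is injective, since the partial derivatives of $F$ have no linear syzygy. Keep $\xi_R$ on a complement of its image spanned by monomials, and redefine $\xi_R(G_A)$ to be minus the vector field of $A$ on $\mathbf P$. The bounds and \eqref{variation} are preserved.

By \eqref{variation}, $\xi_R$ maps $M$ into $T_Y/S$. Since $\mathbf P$ is homogeneous, each unit vector of $T_Y/S$ is the image of some $G_A\in M$ of bounded norm. Hence the decomposable map
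\[
s_R=\textstyle\bigwedge^m\xi_R:\ \bigwedge^mM\to\det(T_Y/S)
\]
has norm between a positive constant and $R^{O(1)}$.

We may take $a+\varepsilon$ rational. A multiple $k(\det Q+(a+\varepsilon)H)$ is very ample. Evaluating a basis of its sections on $s_R$ gives an admissible tuple of sections of
\[
\det(T_Y/S)^{\otimes k}\otimes\OO(k(a+\varepsilon)),
\]
of norm comparable to $\|s_R\|^k$. Lemma~\ref{hol} applies, because $\det(T_Y/S)\otimes\OO(d)=\det(T_{\mathbf P}/S)$ is globally generated. Apply Jensen's formula to the holomorphic approximation, between a fixed good circle and a good circle $|z|=R$. This gives the inequality.
\end{proof}

\section{The degree $2n-2$}

Let $\tau\subset T_X\otimes K$ be the tangent line of $f$, and let $N=T_X/\tau$. Let $u$ be a nonconstant affine coordinate of $f$, and put $D=d/du$.

\begin{proposition}\label{ode}
We have $d=2n-2$, and the field $E=\kk(x,Dx,D^2x,\dots)$ is finitely generated over $\kk$.
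\end{proposition}

\begin{proof}
The bundle $N^*$ has rank $n-2\le\kappa+1$ and degree $\kappa+\deg\tau\ge\kappa$. Fix $0<\eta<1/(dn)$. Choose $P_0\subset N^*$ of least rank $m$ such that
\[
\deg P_0-\eta m\ge\kappa-\eta(n-2).
\]
Then $\mu_{\min}(P_0)\ge\eta$. Apply Theorem~\ref{fol}, and then Proposition~\ref{clemens} with $S=P_0^\perp$. By Proposition~\ref{nef}(i),
\[
\kappa-\frac1d<\deg P_0\le m\Bigl(1-\frac1d\Bigr).
\]
So $m>\kappa$. This forces $d=2n-2$ and $P_0=N^*$.

The image of $N^*$ in $\Omega$ is spanned by the forms $dx_i-(Dx_i)du$, and
\[
\nabla\bigl(da-(Da)du\bigr)=u'\bigl(d(Da)-(D^2a)du\bigr).
\]
The spaces $P_j$ in the proof of Theorem~\ref{fol} stabilize, so $E$ has finite transcendence degree. Finally, $\kk(x,\dots,D^{j+1}x)$ is stable under $D$ as soon as it is algebraic over $\kk(x,\dots,D^jx)$.
\end{proof}

\begin{proposition}\label{limit}
There are a finitely generated field $E_1$, with $E\subset E_1\subset\mathcal M$ and $DE_1\subset E_1$, and a quotient $Q$ of $M$ of rank $n-2$, defined over $E_1$, such that
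\[
T_{\det Q}\lesssim-(n-3)T.
\]
\end{proposition}

\begin{proof}
Construct $\xi_R$ as in the proof of Proposition~\ref{clemens}, with $Y=X$, $\mathcal G=E\cdot D$ and $S=\tau$. We show that these maps converge along the powers of $2$.

Fix $G\in V$. By \eqref{variation}, the difference $\eta_R=\xi_R(G)-\xi_{2R}(G)$ takes values in $N$. Since $\kappa=n-3$, we have a decomposable map
\[
s_R=f'\wedge\eta_R\wedge\textstyle\bigwedge^\kappa\xi_R:\ \bigwedge^\kappa M\to\OO(-\kappa).
\]
Its norm is at most $R^{O(1)}$. It is at least a constant times $\|f'\wedge\eta_R\|$, by the uniform surjectivity of $\xi_R:M\to N$.

By Proposition~\ref{nef}(i), the class $k(\det Q+\kappa H)-H$ is very ample on $\Gr_\kappa(M)$ for large $k$. Evaluate its sections on $s_R$ and apply Lemma~\ref{hol}. We get a holomorphic tuple $\Phi_R$ of sections of $f^*\OO(-1)$. Up to an error $e^{-R}$, its norm at good points is comparable to $\|s_R\|^k$.

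Let $\omega$ be the Fubini--Study form. Then $dd^c\log\|\Phi_R\|\ge f^*\omega$. Green's formula on a good circle of radius between $R-1$ and $R$ gives
\[
\log\|\Phi_R(z)\|\le C\log R-\frac{\log R}3\int_{|\zeta|<\sqrt R}f^*\omega\qquad(|z|\le\sqrt R).
\]
The area of $f$ is infinite. So, at the good points of $|z|\le\sqrt R$, the norm $\|f'\wedge\eta_R\|$ decays faster than any power of $R$.

Consider the admissible sections
\[
f'\wedge\xi_R(G),\qquad f'\wedge\textstyle\bigwedge^{n-1}\xi_R,
\]
viewed as tuples of sections of $f^*\OO(3)$ and $f^*\OO(n+1)$. By the last estimate, their holomorphic approximations converge uniformly on each good circle, hence locally uniformly on $\C$. The limits of the first ones define a linear map $\xi:V\to T_{\PP^n}/\tau$ with meromorphic entries. It satisfies \eqref{variation}, and it is generically onto because of its values on the $G_A$.

On a good circle $|z|=r$, compare the limits with the terms of index $R\in[r^2,2r^2)$. We find that they have norm $r^{O(1)}$. Thus $\xi$ is defined over $\mathcal M$, and $f'\wedge\bigwedge^{n-1}\xi$ is a nonzero entire section of $\bigwedge^{n-1}V^*\otimes f^*\OO(n+1)$, of norm $r^{O(1)}$ on good circles. With $U=\ker\xi$, Jensen's formula gives
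\[
T_{\det(V/U)}\lesssim(n+1)T.
\]
By \eqref{variation}, $U\subset M$. Since $V/M=\OO(d)$, the quotient $Q=M/U$ has the required rank and degree.

It remains to define $E_1$. The entries of $\xi(G_A)$ lie in $E$. By Theorem~\ref{sard}(c), each of the other entries is locally a limit of components of solutions of the variational equation. These components form a finite dimensional space, so the entry is itself such a component. The variational equation is a linear system for $D$ with coefficients in $E$. Hence $E$, the entries of $\xi$ and their $D$-derivatives generate a finitely generated field $E_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $(n,d)=(4,6)$ we discard one more null set, so that $X$ contains no plane curve of geometric genus at most one (see also \cite{LZ}). This is possible by a dimension count. For $2\le e\le6$, integral plane curves of degree $e$ and genus at most one in $\PP^4$ depend on at most $6+3e$ parameters. Each imposes $28-\binom{8-e}2>6+3e$ conditions on sextics.

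Suppose that $f$ exists. By Proposition~\ref{ode}, $d=2n-2$. Put $m=n-2\ge2$, and apply Lemma~\ref{scroll}(c) to the quotient $Q$ of Proposition~\ref{limit}, on a model of $E_1$. We obtain
\begin{equation}\label{final}
\sum_{i\le s}T_{L_i}+\binom{j+1}2T_L\lesssim(s+j-m+1)\,T,\qquad2s+j\le m.
\end{equation}

\emph{Case $s\ge1$.} Here $s+j-m+1\le1-s\le0$. If $j>0$ we have $T_L\gtrsim T/d$, by Lemma~\ref{scroll}(a). So \eqref{final} forces $s=1$, $j=0$, $m=2$ and $T_{L_1}\lesssim0$. Thus $X$ is a sextic threefold, and $f(z)$ lies in a plane that depends rationally on $z$.

As $z\to\infty$, the point $f(z)$ approaches a plane section of $X$. All the components of this section have genus at least two. By Brody's lemma, it has a neighbourhood in $X$ whose Kobayashi metric dominates a multiple of the Fubini--Study metric. A cusp has finite Poincar\'e area, so $f$ has finite area near infinity. This is a contradiction.

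\emph{Case $s=0$.} Here $j=m$. We get a line $\ell(z)$ through $f(z)$, defined over $E_1$, with
\[
T_L\lesssim\binom{m+1}2^{-1}T\le\frac T3.
\]
Apply Proposition~\ref{clemens} to $\hat f=(f,\ell):\C\to X'$, with $\mathcal G=E_1\cdot D$ and $S$ the tangent line of $\hat f$. The corank of $S$ is $2n-3=d-1$. By \eqref{flag}, the tautological inequality and Proposition~\ref{nef}(ii),
\[
\Bigl(d-2-\frac n3\Bigr)T\ \lesssim\ T_{K_{X'}}\ \lesssim\ -T_{\det(T_{X'}/S)}\ \lesssim\ \Bigl(\frac{d-1}2+\varepsilon\Bigr)T
\]
for every $\varepsilon>0$. With $d=2n-2$, this gives $n\le15/4$, a contradiction.

Therefore $X$ contains no nonconstant entire curve, and it is hyperbolic by Brody's theorem.
\end{proof}

\end{document}
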